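# Miyaoka's bound for singular hypersurfaces of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hypersurface of degree $d\ge 6$ in $\mathbf P^n$ ($n\ge3$) with isolated singularities has at most $\frac49d(d-1)^{n-1}$ singular points. For nodal surfaces this is Miyaoka's bound. For nodal threefolds it is smaller than Varchenko's spectral bound as soon as $d\ge15$, and it shows that the spectral bound is not asymptotically sharp. We deduce it from a lower bound for the class of a hypersurface in terms of sectional Milnor numbers. We also extend Miyaoka's inequality for simple singularities to all dimensions. The proofs use a rank two subsheaf of the cotangent sheaf of a polar surface.

## Introduction

Let $Y\subset\mathbf P^n$ be a complex hypersurface defined by a polynomial $f$ of degree $d$. We assume throughout that $n\ge3$ and that $Y$ has only isolated singularities. It is a classical problem to bound their number. The Plücker formula gives $|\mathrm{Sing}\,Y|\le\frac12d(d-1)^{n-1}$, see also [4]. Using the semicontinuity of the spectrum, Varchenko [22] proved Arnold's conjecture that the number of ordinary double points is at most
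$$A_n(d)=\#\{k\in\mathbf Z^n\mid 0<k_i<d,\ \ (n-2)d/2+1<\textstyle\sum_ik_i\le nd/2\}.$$
This is attained for cubics and by the Kummer and Burkhardt quartics, see [9], [20]. We have
$$A_3(d)\sim\tfrac{23}{48}d^3,\qquad A_4(d)=\tfrac1{24}d(d-1)(11d^2-27d+22),$$
and Chmutov's examples show that $d^n$ is the correct order of growth, see [1]. The bound is closely tied to the Hodge filtration on the cohomology of $\mathbf P^n\setminus Y$, see [5], (3.5), (4.6) and [6].

For $n=3$, Miyaoka [15] obtained the asymptotically better bound $\frac49d(d-1)^2$ from the inequality $c_1^2\le3c_2$. For $n\ge4$ no asymptotic improvement of Varchenko's bound seems to be known. The difficulty is that inequalities for $c_2$ are tested on surfaces, and a general surface in $Y$ misses the singular points. Our main result is the following.

**Theorem 1.** *Assume either that $d\ge6$, or that $d\ge4$ and the singular points are ordinary double points. Then*
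$$|\mathrm{Sing}\,Y|\le\tfrac49\,d(d-1)^{n-1}.$$

Let $J\subset\mathbf C[x_0,\dots,x_n]$ be the Jacobian ideal of $f$, and $I$ the ideal of the singular points. Let $F$ be the Hodge filtration.

**Corollary 1.** *Let $Y\subset\mathbf P^4$ be a threefold of degree $d\ge4$ whose singularities are ordinary double points. Then*
$$A_4(d)-|\mathrm{Sing}\,Y|\ge\tfrac1{72}\,d(d-1)(d^2-17d+34),$$
$$\dim\mathrm{Gr}_F^2H^4(\mathbf P^4\setminus Y,\mathbf C)=\dim\,(I/J)_{3d-5}\ge\tfrac1{72}(d-1)(d^3-53d^2+106d-72).$$
*In particular, the Arnold number $A_4(d)$ is not attained for any $d\ge15$, and it is not asymptotically sharp.*

Theorem 1 is a special case of an inequality for the class of $Y$. For $y\in\mathrm{Sing}\,Y$, let $\mu_y^{(k)}$ be the Milnor number of the section of $Y$ by a general $k$-plane through $y$, with $\mu_y^{(0)}=1$. Set
$$e_k(y)=\mu_y^{(k+1)}+\mu_y^{(k)},\qquad d^\vee=d(d-1)^{n-1}-\sum_ye_{n-1}(y).\tag{0.1}$$
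By the formula of Teissier and Laumon ([12], [21]), $d^\vee$ is the class of $Y$. The Plücker bound is the inequality $d^\vee\ge0$. Let $\theta_y$ be the Łojasiewicz exponent on $Y$, that is, the least $\theta$ such that $|{\rm d}f(z)|\ge C|z-y|^\theta$ for some $C>0$ and all $z\in Y$ near $y$.

**Theorem 2.** *Assume $d\ge4$. Choose rational numbers $a_y\in[0,1]$ for $y\in\mathrm{Sing}\,Y$, and set*
$$\sigma=\sum_y\bigl(a_y\,e_{n-2}(y)-a_y^2\,e_{n-3}(y)\bigr).$$
*Then $2d^\vee\ge\sigma$, provided that one of the following conditions holds:*

$(A)$ $\ 3\theta_y\le2(d-1)a_y$ *for every* $y\in\mathrm{Sing}\,Y$.

$(B)$ $\ 4\sigma>3(2d-5)\,d(d-1)^{n-3}$.

Some condition is needed, since $d^\vee=0$ for a cone. For $a_y=1$ the conclusion reads
$$\sum_y\bigl(2\mu_y^{(n)}+3\mu_y^{(n-1)}-\mu_y^{(n-3)}\bigr)\le2d(d-1)^{n-1}.\tag{0.2}$$
A lower bound of a different kind, for the polar degree in terms of $\mu_y^{(n-1)}$ at a single point, is due to Huh [10].

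**Corollary 2.** *Assume that the singular points are ordinary $m$-fold points, where $m\ge3$ and $3(m-1)\le2(d-1)$. Then*
$$|\mathrm{Sing}\,Y|\le\frac{2\,d(d-1)^{n-1}}{m^2(2m-3)(m-1)^{n-3}}.$$

For $n=m=3$ this is Wahl's bound, see [23], [7]. It is always smaller than the Plücker bound. For each $m\ge4$ it is also asymptotically smaller than the spectral bound in all sufficiently high dimensions, see (5.2).

For simple singularities there is a more precise statement. If $y$ is of type $A$, $D$ or $E$, let $\mu_y$ be its Milnor number, and $G_y\subset SL_2(\mathbf C)$ the finite subgroup of the same type.

**Theorem 3.** *Assume that $d\ge4$ and that the singularities of $Y$ are simple. Then*
$$\sum_y\Bigl(\mu_y+1-\frac1{|G_y|}\Bigr)\le\tfrac23\,d(d-1)^{n-1}.$$

The case $n=3$ is Miyaoka's theorem [15]. We do not know whether the constant $\frac49$ is optimal for $n=4$. For ordinary double points with $n\ge5$, or with $n=4$ and $d\le14$, we obtain no improvement of Varchenko's bound.

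The idea is to use the critical locus of a general projection $Y\dashrightarrow\mathbf P^3$. This *polar surface* passes through all the singular points. Its own Chern numbers give no useful bound, see (3.4). However, the 1-forms coming from $\mathbf P^3$ generate a rank two subsheaf of its cotangent sheaf whose Chern classes are as small as those of a surface of degree $d$ in $\mathbf P^3$. Miyaoka's inequality applies to this subsheaf.

Sect. 1 contains the form of Miyaoka's inequality that we need. In Sect. 2 we construct the subsheaf and compute its Chern classes. Theorems 1 and 2 and their corollaries are proved in Sect. 3, and Theorem 3 in Sect. 4. Sect. 5 compares the results with the spectral bound.

## 1. Rank two sheaves of logarithmic forms

**1.1. Logarithmic pairs.** In this section surfaces are smooth, connected and projective. An *alteration* is a surjective morphism $\rho:S'\to S$ of surfaces. Pull-back by $\rho$ multiplies intersection numbers by $\deg\rho$, and preserves nefness. Any $\mathbf Q$-divisor becomes integral after an alteration: adjoin suitable roots of local equations of an integral multiple, and resolve the singularities.

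For a vector bundle $\mathcal E$ of rank two on $S$, set
$$\Delta(\mathcal E)=4c_2(\mathcal E)-c_1(\mathcal E)^2.$$
This is unchanged when $\mathcal E$ is tensored with a line bundle.

Let $A$ be a $\mathbf Q$-divisor on $S$. We call $(\mathcal E,A)$ a *logarithmic pair* if there are an alteration $\rho:S'\to S$ with $\rho^*A$ integral, a simple normal crossing divisor $D'\subset S'$, and an injection
$$\rho^*\mathcal E\otimes\mathcal O_{S'}(\rho^*A)\hookrightarrow\Omega^1_{S'}(\log D').\tag{1.1.1}$$
Logarithmic forms pull back to logarithmic forms. So (1.1.1) persists under further alterations, chosen so that the inverse image of $D'$ has simple normal crossings. Hence $(\mathcal E,A-N)$ is also a logarithmic pair for any effective $\mathbf Q$-divisor $N$.

We use the following theorem of Bogomolov [3], in its logarithmic form ([8], Cor. 6.9):
$$\text{an invertible subsheaf of }\Omega_S^1(\log D)\text{ is never big.}\tag{1.1.2}$$

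The next proposition is due to Miyaoka and Sakai ([14], [15], [19]). For versions with rational coefficients, see [11], [16]. We include a proof, following Miyaoka's argument, to cover exactly the form used below.

**1.2. Proposition.** *Let $(\mathcal E,A)$ be a logarithmic pair, and assume that $c=c_1(\mathcal E)+2A$ is pseudo-effective. Then $c^2\le3\Delta(\mathcal E)$.*

*Proof.* Let $c=c^++N$ be the Zariski decomposition, so that $c^+$ is nef, $N$ is effective, and $(c^+)^2\ge c^2$. Replacing $A$ by $A-N/2$, we may assume that $c$ is nef. After an alteration we may replace $\mathcal E$ by $\mathcal E(A)$. Then $\mathcal E\subset\Omega_S^1(\log D)$ and $c=c_1(\mathcal E)$, and we must show $c^2\le3c_2(\mathcal E)$. Suppose on the contrary that
$$c^2/3-c_2(\mathcal E)>0.\tag{1.2.1}$$
This inequality is preserved by alterations.

The Riemann–Roch theorem gives
$$\chi\bigl(\mathrm{Sym}^{3k}\mathcal E(-kc)\bigr)=\tfrac92\bigl(c^2/3-c_2(\mathcal E)\bigr)k^3+O(k^2).$$
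By Serre duality,
$$h^2\bigl(\mathrm{Sym}^{3k}\mathcal E(-kc)\bigr)=h^0\bigl(\mathrm{Sym}^{3k}\mathcal E(K_S-2kc)\bigr)\le h^0\bigl(\mathrm{Sym}^{3k}\mathcal E(-2kc)\bigr)+O(k^2).$$
The last inequality follows by restricting to a fixed smooth curve $C$ with $C-K_S$ effective. So for some $k>0$ and $j\in\{1,2\}$ there is a nonzero morphism $\mathcal O_S(jkc)\to\mathrm{Sym}^{3k}\mathcal E$.

At the generic point this is a binary form of degree $3k$, and after an alteration it is a product of linear forms. These span saturated invertible subsheaves $\mathcal O_S(B_i)\subset\mathcal E$ for $1\le i\le3k$. The product morphism $\mathcal O_S(\sum_iB_i)\to\mathrm{Sym}^{3k}\mathcal E$ vanishes at only finitely many points, so the given morphism factors through it. Therefore $\sum_iB_i-jkc$ is linearly equivalent to an effective divisor.

Let $P=c$ if $c$ is not numerically trivial, and let $P$ be ample otherwise. Then some $B=B_i$ satisfies $B\cdot P\ge\frac j3\,c\cdot P$. In both cases we get
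$$B\cdot P\ge0,\qquad B\cdot c\ge c^2/3.$$
Since $\mathcal E(-B)$ has a section with finitely many zeros, we have $c_2(\mathcal E)-B\cdot c+B^2\ge0$. By (1.2.1) it follows that $B^2>0$, so that $B$ or $-B$ is big. A big class has positive intersection with every nef class which is not numerically trivial. Hence $B$ is big, contradicting (1.1.2). This proves the proposition.

## 2. Polar surfaces

**2.1. Polar multiplicities.** Set $f_i=\partial f/\partial x_i$. Let $\tau:\widetilde Y\to Y$ be a projective resolution which is an isomorphism over the smooth locus, such that $\tau^{-1}(\mathrm{Sing}\,Y)$ is a simple normal crossing divisor. We may assume that the Jacobian ideal and the maximal ideals $\mathfrak m_y$ of the singular points become invertible:
$$J\,\mathcal O_{\widetilde Y}=\mathcal O_{\widetilde Y}(-Z),\qquad\mathfrak m_y\mathcal O_{\widetilde Y}=\mathcal O_{\widetilde Y}(-M_y).$$
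Write $Z=\sum_yZ_y$, with $Z_y$ supported on $\tau^{-1}(y)$. By the definition of $\theta_y$,
$$M_y\le Z_y\le\theta_yM_y.\tag{2.1.1}$$

By Teissier ([21], Ch. I, §2 and Ch. II, §1), the $e_k(y)$ are the mixed multiplicities of the Jacobian ideal and the maximal ideal in $\mathcal O_{Y,y}$. In other words,
$$e_k(y)=-(-Z_y)^k\cdot(-M_y)^{n-1-k}\qquad(0\le k\le n-1).\tag{2.1.2}$$
The divisors $-Z_y$ and $-M_y$ are nef on $\tau^{-1}(y)$, and $e_0(y)$ is the multiplicity of $Y$ at $y$. So (2.1.1–2) imply
$$2\le e_0(y)\le e_1(y)\le\cdots\le e_{n-1}(y).\tag{2.1.3}$$
For an ordinary $m$-fold point we have $\theta_y=m-1$ and $e_k(y)=m(m-1)^k$.

Let $H$ be the pull-back of the hyperplane class, and set
$$L=(d-1)H-Z.$$
The $f_i$ define sections which generate $\mathcal O_{\widetilde Y}(L)$. In particular $L$ is nef, and $L^{n-1}=d^\vee$ by (0.1) and (2.1.2).

**2.2. The polar surface.** Choose general coordinates $x_0,\dots,x_n$. Then $f_4,\dots,f_n$ are general members of the linear system spanned by the partial derivatives. Set
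$$S_0=\{f=f_4=\cdots=f_n=0\}\subset\mathbf P^n.$$
Let $S\subset\widetilde Y$ be the common zero locus of $f_4,\dots,f_n$, viewed as sections of $\mathcal O_{\widetilde Y}(L)$. For $n=3$ we have $S_0=Y$ and $S=\widetilde Y$.

By Bertini's theorem, $S$ is smooth of pure dimension two, and $D=S\cap\tau^{-1}(\mathrm{Sing}\,Y)$ is a simple normal crossing divisor on $S$. Moreover $\tau$ identifies $S\setminus D$ with $S_0\setminus\mathrm{Sing}\,Y$. So $S_0$ is a two-dimensional complete intersection with isolated singularities. It is therefore connected and normal, and $S\to S_0$ is a resolution.

We keep the same letters for the restrictions of divisors to $S$. The class of $S$ is $L^{n-3}$, and $H$ is trivial near $D$. So (2.1.2) gives the following intersection numbers **on $S$**:
$$\begin{gathered}H^2=d(d-1)^{n-3},\qquad H\cdot L=(d-1)H^2,\qquad L^2=d^\vee,\\ H\cdot M_y=0,\qquad L\cdot M_y=e_{n-2}(y),\qquad M_y^2=-e_{n-3}(y).\end{gathered}\tag{2.2.1}$$

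Let $\Pi=\{x_0=\cdots=x_3=0\}$. A point of $S_0\cap\Pi$ would be a singular point of the general linear section $Y\cap\Pi$. So $S_0\cap\Pi=\emptyset$, and $(x_0:\cdots:x_3)$ defines a finite morphism
$$\pi:S_0\to\mathbf P^3.$$
We denote its composition with $S\to S_0$ also by $\pi$.

**2.3. The sheaf $\mathcal E$.** Euler's relation gives $\sum_{i=0}^3x_if_i=0$ on $S_0$. Hence
$$\omega=\sum_{i=0}^3f_i\,{\rm d}x_i$$
is a section of $\pi^*\Omega^1_{\mathbf P^3}(d)$. It vanishes exactly at $\mathrm{Sing}\,Y$. On $S$ its coefficients generate $\mathcal O_S(L)$. So $\omega$ defines a line subbundle, and we get an exact sequence of vector bundles
$$0\to\mathcal O_S(-L-H)\xrightarrow{\ \omega\ }\pi^*\Omega^1_{\mathbf P^3}\to\mathcal E\to0,\tag{2.3.1}$$
where $\mathcal E$ has rank two. By the Euler sequence, the total Chern class of $\mathcal E(H)$ is $(1+H)^{-1}(1-L)^{-1}$. Thus
$$c_1(\mathcal E(H))=L-H,\qquad c_2(\mathcal E(H))=L^2-H\cdot L+H^2,\tag{2.3.2}$$
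and consequently
$$c_1(\mathcal E)=L-3H,\qquad\Delta(\mathcal E)=3L^2-2H\cdot L+3H^2.\tag{2.3.3}$$

**2.4. Lemma.** *The differential of $\pi$ induces an injection $\mathcal E\hookrightarrow\Omega^1_S$. Its image is contained in $\Omega_S^1(\log D)(-\sum_yM_y)$. In particular, $(\mathcal E,\sum_ya_yM_y)$ is a logarithmic pair for any rational numbers $a_y\in[0,1]$.*

*Proof.* On the chart $x_0=1$ we have $\omega={\rm d}f-\sum_{j\ge4}f_j\,{\rm d}x_j$, and the image of this form in $\Omega_S^1$ is zero. So $\pi^*\Omega^1_{\mathbf P^3}\to\Omega^1_S$ factors through $\mathcal E$. Since $\pi$ is generically finite, the induced morphism $\mathcal E\to\Omega^1_S$ is generically bijective, and hence injective.

Near $\tau^{-1}(y)$, the image is generated by the differentials of three functions $u\in\mathfrak m_y$, namely affine coordinates of $\mathbf P^3$ centered at $\pi(y)$. Take local coordinates $z_1,z_2$ on $S$ in which $M_y$ is defined by $z_1^\alpha z_2^\beta$. Then $u=z_1^\alpha z_2^\beta w$ with $w$ holomorphic, and
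$${\rm d}u=z_1^\alpha z_2^\beta\Bigl({\rm d}w+\alpha w\frac{{\rm d}z_1}{z_1}+\beta w\frac{{\rm d}z_2}{z_2}\Bigr).$$
This gives the second assertion. The last one follows from (1.1).

## 3. Proofs of Theorems 1 and 2

**3.1. Proof of Theorem 2.** On the surface $S$, set
$$A=\sum_ya_yM_y,\qquad c=c_1(\mathcal E)+2A=L-3H+2A.$$
By (2.2.1) we have $H\cdot A=0$ and $L\cdot A+A^2=\sigma$. Hence
$$c^2=L^2-6H\cdot L+9H^2+4\sigma.\tag{3.1.1}$$
Comparing this with (2.3.3), we obtain
$$3\Delta(\mathcal E)-c^2=8d^\vee-4\sigma.\tag{3.1.2}$$
By Proposition (1.2) and Lemma (2.4), it remains to show that $c$ is pseudo-effective.

Assume $(A)$. We have
$$(d-1)c=(d-4)L+\sum_y\bigl(2(d-1)a_yM_y-3Z_y\bigr).$$
The first term is nef since $d\ge4$, and the second is effective by (2.1.1).

Assume $(B)$. By (2.2.1) and (3.1.1),
$$c^2=d^\vee+4\sigma-3(2d-5)\,d(d-1)^{n-3}>0,$$
because $d^\vee\ge0$. So $c$ or $-c$ is big. Since $c\cdot H=(d-4)H^2\ge0$, it is $c$ that is big. Theorem 2 is thus proved.

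**3.2. Proof of Theorem 1.** Let $\nu=|\mathrm{Sing}\,Y|$, and take $a_y=\frac12$ for all $y$. By (2.1.3),
$$\sigma\ge\nu/2,\qquad d^\vee\le d(d-1)^{n-1}-2\nu.$$
So the inequality $2d^\vee\ge\sigma$ implies $\frac92\nu\le2d(d-1)^{n-1}$, which is the assertion.

If the singular points are ordinary double points, then $\theta_y=1$, and $(A)$ holds for $d\ge4$.

In the general case with $d\ge6$, suppose that $\nu>\frac49d(d-1)^{n-1}$. Then $4\sigma>\frac89d(d-1)^{n-1}$. This implies $(B)$, since
$$8(d-1)^2-27(2d-5)=(2d-11)(4d-13)>0.$$
So Theorem 2 applies and gives a contradiction. This proves Theorem 1.

**3.3. Proofs of Corollaries 1 and 2.** The first inequality of Corollary 1 follows from Theorem 1 and the identity
$$A_4(d)-\tfrac49d(d-1)^3=\tfrac1{72}d(d-1)(d^2-17d+34).$$

The equality in the second assertion is [5], Thm. 2.2. By duality, $\mathrm{Gr}_F^2H^4(\mathbf P^4\setminus Y,\mathbf C)$ and $\mathrm{Gr}_F^2H^3(Y,\mathbf C)$ have the same dimension. Let $H^3_{\lim}$ be the limit mixed Hodge structure of a general smoothing of $Y$. There is an exact sequence ([5], (3.4.5), (3.5.1))
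$$0\to H^3(Y,\mathbf Q)\to H^3_{\lim}\to\mathbf Q(-2)^{\oplus\nu},$$
and Griffiths' theorem gives
$$\dim\mathrm{Gr}_F^2H^3_{\lim}=\tbinom{2d-1}4-5\tbinom d4=\tfrac1{24}(d-1)(d-2)(11d^2-17d+12).$$
Subtracting $\frac49d(d-1)^3$, we get the stated lower bound.

For Corollary 2, take $a_y=1$. Condition $(A)$ is then the hypothesis $3(m-1)\le2(d-1)$, which also implies $d\ge4$. Since $\mu_y^{(k)}=(m-1)^k$, each summand in (0.2) equals $m^2(2m-3)(m-1)^{n-3}$. This gives Corollary 2.

**3.4. Remarks.** (i) For ordinary double points and $d\ge4$, the proof shows that
$$|\mathrm{Sing}\,Y|\le4d^\vee.$$
Equality holds for the Kummer surface, which has 16 nodes and class 4.

(ii) It is essential to use $\mathcal E$ rather than $\Omega_S^1$. For $n=4$, the surface $S_0$ is a complete intersection of type $(d,d-1)$, and a smooth surface of this type has $c_1^2\sim4d^4$ and $c_2\sim3d^4$. Applying [15] to $S_0$ itself would give only the constant $\frac{10}9$, which is worse than the Plücker bound. The two sheaves differ along the ramification curve of $\pi$.

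## 4. Proof of Theorem 3

**4.1. Local structure of the polar surface.** Assume that the singularities of $Y$ are simple. Let $\mathcal E_0$ be the cokernel of $\omega:\mathcal O_{S_0}(-d)\to\pi^*\Omega^1_{\mathbf P^3}$ on $S_0$. It agrees with $\mathcal E$ outside $\mathrm{Sing}\,Y$.

Since the coordinates are general, every $y\in\mathrm{Sing}\,Y$ lies in the chart $x_0=1$. The Hessian of $f$ at $y$ has rank at least $n-2$, so we may also assume that the matrix $(\partial_i\partial_jf(y))_{4\le i,j\le n}$ is invertible. Then $W=\{f_4=\cdots=f_n=0\}$ is smooth at $y$, with local coordinates $x_1,x_2,x_3$.

Set $g=f|_W$. By the Morse lemma with parameters, $f$ is equivalent at $y$ to the sum of $g$ and $n-3$ squares of new variables. So $(S_0,y)=\{g=0\}$ is the rational double point of the same type as $(Y,y)$. Let
$$q_y:(\mathbf C^2,0)\to(\mathbf C^2/G_y,0)\cong(S_0,y)$$
be the quotient map. We have $\partial g/\partial x_i=f_i|_W$ for $i=1,2,3$, and hence
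$$\mathcal E_0=\Omega^1_{S_0}\quad\text{near }y.\tag{4.1.1}$$

Set $\ell_y=x_1-x_1(y)$, and let $\mu'_y$ be the Milnor number of the restriction of $g$ to $\{\ell_y=0\}$. As sections of $\mathcal O_S(L)$, the general polars $f_2,f_3$ have finitely many common zeros. None of these lies on $D$, and their total multiplicity is $d^\vee$. The Lê–Greuel formula [13] gives
$$\dim\mathcal O_{S_0,y}/(f_2,f_3)=\mu_y+\mu'_y.$$
So Bézout's theorem yields
$$d^\vee=d(d-1)^{n-1}-\sum_y(\mu_y+\mu'_y).\tag{4.1.2}$$

The Milnor fiber of $\ell_y$ on $(S_0,y)$ is a smoothing of the plane curve germ $\{g=\ell_y=0\}$. So it has Euler characteristic $1-\mu'_y$. The function $\ell_y\circ q_y$ has an isolated critical point, and its Milnor fiber is an unramified covering of degree $|G_y|$ of the previous one. Therefore
$$\mu(\ell_y\circ q_y)=1+|G_y|(\mu'_y-1).\tag{4.1.3}$$

**4.2. A global covering.** We use a construction of Mumford ([17], §2). There is a finite morphism $\rho:\bar S\to S_0$, with $\bar S$ normal and irreducible, such that for every $z\in\rho^{-1}(y)$ the germ $(\bar S,z)\to(S_0,y)$ factors as $q_y\circ\varphi_z$ with $\varphi_z:(\bar S,z)\to(\mathbf C^2,0)$.

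Indeed, $(S_0,y)$ and $(\mathbf C^2/G_y,0)$ have a common étale neighborhood by [2], Cor. 2.6. Pulling back the quotient map to it, we get a finite extension of $\mathbf C(S_0)$. Let $\bar S$ be the normalization of $S_0$ in a finite Galois extension containing these extensions for all $y$. The factorization exists at one point above each $y$, and hence at all of them by the Galois action. Counting degrees, we have
$$\sum_{z\in\rho^{-1}(y)}\deg\varphi_z=\frac{\deg\rho}{|G_y|}.\tag{4.2.1}$$

Define a vector bundle $\bar{\mathcal E}$ on $\bar S$ to be $\rho^*\mathcal E_0$ outside $\rho^{-1}(\mathrm{Sing}\,Y)$, and $\varphi_z^*\Omega^1_{\mathbf C^2}$ near each $z\in\rho^{-1}(\mathrm{Sing}\,Y)$. These definitions agree on the overlaps by (4.1.1), since $q_y$ is étale outside the origin. The bundle is algebraic by GAGA. Moreover
$$\det\bar{\mathcal E}\cong\rho^*\mathcal O_{S_0}(d-4),\tag{4.2.2}$$
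because this holds outside a finite subset of the normal surface $\bar S$.

Let $S'\to\bar S$ be a resolution. The pull-back of $\bar{\mathcal E}$ injects into $\Omega^1_{S'}$, by Lemma (2.4) and the holomorphy of the $\varphi_z$. Its determinant is nef since $d\ge4$. So Proposition (1.2), with $A=0$, gives
$$c_1(\bar{\mathcal E})^2\le3c_2(\bar{\mathcal E}).\tag{4.2.3}$$

**4.3. Calculation of $c_2(\bar{\mathcal E})$.** Consider the section
$$s=x_0\,{\rm d}x_1-x_1\,{\rm d}x_0$$
of $\pi^*\Omega^1_{\mathbf P^3}(2)$. By (2.3.1), its image in $\mathcal E(2H)$ can vanish only where $x_0=x_1=0$, or where the sections $f_2,f_3$ of $\mathcal O_S(L)$ both vanish. These two sets are finite and disjoint from $D$. So the zeros of $s$ in $\mathcal E_0(2)$ on $S_0\setminus\mathrm{Sing}\,Y$ have total multiplicity
$$c_2(\mathcal E(2H))=L^2+H^2=d^\vee+H^2,$$
where we used (2.3.2).

The form $s$ also defines a section of $\bar{\mathcal E}(2)$. Near $z\in\rho^{-1}(y)$ it is the pull-back of ${\rm d}(\ell_y\circ q_y)$ by $\varphi_z$. It therefore has an isolated zero at $z$, of multiplicity $\deg\varphi_z\cdot\mu(\ell_y\circ q_y)$. Since $\bar S$ is Cohen–Macaulay, $c_2(\bar{\mathcal E}(2))$ is the sum of the multiplicities of all the zeros. Using (4.1.2–3) and (4.2.1), we obtain
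$$\frac{c_2(\bar{\mathcal E}(2))}{\deg\rho}=d^\vee+H^2+\sum_y\Bigl(\mu'_y-1+\frac1{|G_y|}\Bigr)=(d^2-2d+2)H^2-\Sigma,$$
where $\Sigma=\sum_y(\mu_y+1-1/|G_y|)$. Together with (4.2.2) this gives
$$\frac{c_1(\bar{\mathcal E})^2}{\deg\rho}=(d-4)^2H^2,\qquad\frac{c_2(\bar{\mathcal E})}{\deg\rho}=(d^2-4d+6)H^2-\Sigma.$$
So (4.2.3) becomes $3\Sigma\le2(d-1)^2H^2$. As $H^2=d(d-1)^{n-3}$, Theorem 3 follows.

## 5. Comparison with the spectral bound

**5.1. The spectral constant.** Assume that $Y$ has $\nu$ singular points, all of a fixed type. We normalize the spectrum to lie in $(0,n)$, and let $s(t)$ be the number of spectral numbers of this type in $(t-1,t)$. Varchenko's theorem [22] states that, for every real $t$,
$$\nu\,s(t)\le\#\{k\in\mathbf Z^n\mid0<k_i<d,\ \ t-1<\textstyle\sum_ik_i/d<t\}.$$
The right-hand side is $v_n(t)d^n+O(d^{n-1})$, where
$$v_n(t)=\mathrm{vol}\Bigl\{u\in[0,1]^n\Bigm|t-1<\sum_iu_i<t\Bigr\}=\frac1{n!}\sum_{0\le j\le t}(-1)^j\binom{n+1}j(t-j)^n.$$
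So the best bound given by the spectrum is asymptotic to $\kappa\,d^n$ as $d\to\infty$, where
$$\kappa=\inf_{s(t)\ne0}v_n(t)/s(t).$$
Half-open intervals give the same constant. Let $\kappa_n(m)$ be its value for ordinary $m$-fold points.

**5.2. Proposition.** *For each $m\ge4$ and all sufficiently large $n$, we have*
$$\frac2{m^2(2m-3)(m-1)^{n-3}}<\kappa_n(m).$$

*Proof.* Let $U$ be uniformly distributed on $[-\frac12,\frac12]$, and $X$ uniformly distributed on $\{\frac km-\frac12\mid0<k<m\}$. Let $K_U,K_X$ be the logarithms of their moment generating functions. For $\lambda\ne0$,
$$e^{K_X(\lambda)}=\frac{\sinh((m-1)\lambda/2m)}{(m-1)\sinh(\lambda/2m)}<\frac{\sinh(\lambda/2)}{\lambda/2}=e^{K_U(\lambda)}.\tag{5.2.1}$$
Set $b=t-\frac{n+1}2$. Then $v_n(t)$ and $s(t)/(m-1)^n$ are the probabilities that a sum of $n$ independent copies of $U$, respectively of $X$, lies in $(b-\frac12,b+\frac12)$.

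Define $\lambda$ by $nK_U'(\lambda)=b$. If $s(t)\ne0$, then $|b|/n\le\frac12-\frac1m+\frac1{2n}$, so $\lambda$ stays in a fixed compact set for large $n$. Tilt both distributions by $e^{\lambda x}$ and apply the local limit theorem ([18], Ch. VII), whose estimates are uniform for such $\lambda$. The interval contains at most $m$ points of the lattice of span $1/m$, so we get
$$v_n(t)\ge(1+o(1))\frac{e^{nK_U(\lambda)-\lambda b-|\lambda|/2}}{\sqrt{2\pi nK_U''(\lambda)}},\qquad\frac{s(t)}{(m-1)^n}\le(1+o(1))\frac{e^{nK_X(\lambda)-\lambda b+|\lambda|/2}}{\sqrt{2\pi nK_X''(\lambda)}}.$$
By (5.2.1), the quotient of the second bound by the first tends to zero uniformly outside any neighborhood of $\lambda=0$. Since $K_U''(0)=\frac1{12}$ and $K_X''(0)=\frac{m-2}{12m}$, it follows that
$$\liminf_{n\to\infty}\,(m-1)^n\kappa_n(m)\ge\sqrt{1-2/m}.$$
It remains to check that $2(m-1)^3<m^2(2m-3)\sqrt{1-2/m}$. With $w=m-1$, the difference of the squares of the two sides is
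$$4w^5-7w^4-6w^3+4w^2+2w-1,$$
which is positive for $w\ge3$. This proves the proposition.

**5.3. Examples.** The table gives the coefficient of $d^n$ in each bound for the number of singular points. The spectral constants are computed from (5.1). The last column comes from Theorems 1 and 3 and Corollary 2.

| $n$ | singularity | Plücker | spectrum | this paper |
|---|---|---|---|---|
| 4 | $A_1$ | $1/2$ | $11/24\approx0.4583$ | $4/9\approx0.4444$ |
| 4 | $A_2$ | $1/3$ | $2761/10368\approx0.2663$ | $1/4$ |
| 4 | ordinary triple point | $1/24$ | $377/9072\approx0.0416$ | $1/27\approx0.0370$ |
| 5 | ordinary triple point | $1/48$ | $7249/364500\approx0.0199$ | $1/54\approx0.0185$ |
| 5 | $A_1$ | $1/2$ | $841/1920\approx0.4380$ | $4/9\approx0.4444$ |

The last line shows where the improvement for ordinary double points stops. Whether $A_n(d)$ is asymptotically sharp for some $n\ge5$ remains open.
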